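# The number of distinct geodesic lengths in hyperbolic surfaces and 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A non-elementary geometrically finite hyperbolic surface or 3-manifold with critical exponent $\delta$ has $e^{(\delta+o(1))X}$ closed geodesics of length at most $X$. We prove that the exponential growth rate of the number of *distinct* lengths equals $\delta/2$ in the arithmetic case and is strictly larger otherwise. It equals $\delta$ as soon as one trace is transcendental. In particular, a non-arithmetic Fuchsian lattice has at least $Y^{1+c}$ distinct traces of size at most $Y$, which strengthens the conjectures of Sarnak and Schmutz by a power.

## 1. Introduction

Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be discrete, finitely generated, non-elementary and geometrically finite, with critical exponent $\delta\in(0,2]$. This includes every non-elementary finitely generated Fuchsian group and every lattice. Let $\tilde\Gamma$ be its preimage in $\mathrm{SL}_2(\mathbb C)$. Counting without multiplicity, put

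$$\mathcal L(X)=\#\{\text{translation lengths}\le X\text{ of loxodromic elements of }\Gamma\},$$
$$\mathcal T(Y)=\#\{t\in\operatorname{tr}\tilde\Gamma:|t|\le Y\}.$$

The trace determines the length, so $\mathcal L(X)\le\mathcal T(2\cosh(X/2))$. Call $\Gamma$ *arithmetic* if a finite-index subgroup is conjugate to an arithmetic lattice in $\mathrm{PSL}_2(\mathbb R)$ or $\mathrm{PSL}_2(\mathbb C)$. In these cases $\delta=1$ or $\delta=2$ respectively.

### Previous results

Luo and Sarnak [LS] proved that arithmetic Fuchsian lattices have *bounded clustering*: a bounded number of traces in each unit interval. Sarnak [Sn] conjectured the converse. Schmutz [Sc] made the stronger conjecture that a Fuchsian lattice with $\mathcal T(Y)=O(Y)$ is arithmetic.

* **Lattices with cusps.** Geninska and Leuzinger [GL] proved Sarnak's conjecture in this case, and Hao extended it to cusped Kleinian lattices (see [Bo, §1]). Hao [H] also proved that a cusped Fuchsian lattice with $\mathcal T(Y)=o(Y\log\log\log Y)$ is arithmetic.
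* **Cocompact lattices.** Bogachev [Bo] proved that a lattice has uniformly separated traces exactly when it is derived from a quaternion algebra. His introduction lists cocompact bounded clustering as open. His acknowledgements report that he and Kolpakov later had an AI model propose solutions of both Sarnak's and Schmutz's conjectures. I have not seen that manuscript, and I claim no priority for the two conjectures as stated.
* **Generic surfaces.** Hao [H] proved that, for genus at least $3$ and any $\epsilon>0$, the trace growth exceeds $Y^{2-\epsilon}$ on a set of positive Weil–Petersson volume. He conjectured that this set has full volume for some $\epsilon<1$ and all large genera.
* **Upper bounds.** Belolipetsky, Cosac, Dória and Teixeira Paula [BCDT] proved $\mathcal T(Y)\ll Y^{2-c}$ for certain non-arithmetic cocompact Fuchsian groups with algebraic traces.

### Results

**Theorem 1.** *Let $\Gamma$ be as above.*

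*(a) If $\Gamma$ is arithmetic, then $\mathcal L(X)=e^{(\delta/2+o(1))X}$.*

*(b) If $\Gamma$ is not arithmetic, there is $c=c(\Gamma)>0$ such that $\mathcal L(X)\ge e^{(\delta/2+c)X}$ for all large $X$.*

*(c) If some trace of $\Gamma$ is transcendental, then $\mathcal L(X)=e^{(\delta+o(1))X}$.*

*The same statements hold with $\mathcal T(e^{X/2})$ in place of $\mathcal L(X)$.*

The new results are (b) and (c). Part (a), whose upper bound is classical, shows that the threshold in (b) is the right one. Schmutz's conjecture asserts only that $\mathcal T(Y)/Y$ is unbounded for non-arithmetic Fuchsian lattices. To my knowledge, the power gain in (b) was not known even for general cusped surfaces, and (c) was not known even for generic closed surfaces. By [BCDT], the conclusion of (c) fails for some non-arithmetic groups with algebraic traces.

**Corollary 2.**

1. *Every non-arithmetic lattice in $\mathrm{PSL}_2(\mathbb R)$ has $\mathcal T(Y)\ge Y^{1+c}$ for some $c>0$ and all large $Y$. In $\mathrm{PSL}_2(\mathbb C)$ the bound is $Y^{2+c}$. Hence the conjectures of Sarnak and Schmutz hold, as do their Kleinian analogues.*
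2. *A finite-volume hyperbolic 3-manifold with $\liminf e^{-X}\mathcal L(X)<\infty$ is arithmetic. This answers a problem posed in [H, §1].*
3. *In every genus $g\ge2$, all but countably many closed hyperbolic surfaces have $\mathcal T(Y)=Y^{2+o(1)}$. This proves Hao's conjecture for every $\epsilon>0$ and every genus.*

For item 3, recall that finitely many traces determine the surface, so only countably many surfaces have all traces algebraic.

### Method

Fix $P$ in the group. By a divisor bound, the pair $(\operatorname{tr}A,\operatorname{tr}AP)$ almost determines $A$. This gives the square-root bound in (a). If $P$ is scalar modulo an ideal, the two traces also satisfy a congruence. They then share information, so each must carry more than half of the information in $A$.

For (b) we need equidistribution modulo exponentially large ideals, with group elements weighted by hyperbolic distance. We use the mechanism of Sarkar [Sa], which builds on work of Bourgain–Gamburd–Sarnak, Oh–Winter and Bourgain–Kontorovich–Magee. One isolates, inside a Patterson–Sullivan transfer operator, a piece with comparable weights on generators of a Zariski dense group. Expansion then contracts the whole operator, uniformly in the modulus. The theorem of [Sa] concerns subgroups of arithmetic lattices, so Section 3 builds a version of this mechanism for all geometrically finite groups.

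For (c) we use the same operator, and replace congruence quotients by non-faithful specializations in characteristic zero.

## 2. Conventions and quoted results

Let $\Lambda<\tilde\Gamma$ be torsion-free of finite index (Selberg's lemma). It suffices to prove the lower bounds using elements of $\Lambda$. Fix a finite symmetric generating set $\Omega\ni1$ of $\Lambda$, with word length $|\gamma|$.

Let $\|\cdot\|$ be the operator norm and $o$ the centre of the ball model, so that $d(o,\gamma o)=2\log\|\gamma\|$. The translation length $l(\gamma)$ is twice the logarithm of the spectral radius. Thus $l(\gamma)\le2\log\|\gamma\|$. Elements of $\Lambda$ that are not loxodromic have trace $\pm2$.

Let $R\subset\mathbb C$ be a finitely generated ring containing the matrix entries of $\Lambda$ and their complex conjugates. After inverting one element, $R$ is smooth over $\mathbb Z$, hence integrally closed. A ring homomorphism $\varphi:R\to\mathbb C$, applied entrywise, gives a *specialization* $\rho:\Lambda\to\mathrm{SL}_2(\mathbb C)$. We call it *algebraic* if $\varphi(R)$ lies in a number field.

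We use the following known results.

**(Q1) Conformal measures** [P, Su1]. On the limit set $\partial\Lambda$ put
$$f_\gamma(\xi)=\left(\frac{1-|\gamma o|^2}{|\gamma o-\xi|^2}\right)^{\delta}.$$
Then $f_{\gamma\gamma'}(\xi)=f_\gamma(\xi)f_{\gamma'}(\gamma^{-1}\xi)$. There is a probability measure $\nu$, carried by the conical limit points, with $\int f_\gamma\,d\nu=1$ for all $\gamma$. A geometrically finite group with $\delta=2$ is a lattice. A finitely generated Fuchsian group has $\delta\le1$, with equality only for lattices.

**(Q2) Discreteness** [J]. If $\langle A,B\rangle$ is discrete and non-elementary, then $|\operatorname{tr}^2A-4|+|\operatorname{tr}[A,B]-2|\ge1$. A limit of discrete faithful representations of $\Lambda$ is discrete and faithful.

**(Q3) Entropy** [KV, Le, K]. Let $\mu$ be a finitely supported probability measure on $\mathrm{SL}_2(\mathbb C)$ whose support generates a group $G$ as a semigroup. Write $H$ for Shannon entropy and $D(\cdot\|\cdot)$ for relative entropy. Every $\mu$-stationary probability measure $\omega$ on $\mathbb P^1(\mathbb C)$ satisfies
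$$\sum_g\mu(g)\,D(g\omega\,\|\,\omega)\le\lim_N H(\mu^{*N})/N.$$
If $G$ is discrete and non-elementary, then $\omega$ is unique and equality holds.

**(Q4) Trace fields** [T], [MR, Chapters 3 and 8]. Let $\Delta<\tilde\Gamma$ have finite index, and let $\Delta^{(2)}$ be its finite-index subgroup generated by squares. The field $K=\mathbb Q(\operatorname{tr}\Delta^{(2)})$ is independent of $\Delta$, and the $K$-span of $\Delta^{(2)}$ is a quaternion algebra. If $K\subset\mathbb R$, then $\Delta^{(2)}$ is conjugate into $\mathrm{SL}_2(\mathbb R)$. If all traces are algebraic, then $\tilde\Gamma$ is conjugate into $\mathrm{SL}_2$ of a number field. Finally, $\Gamma$ is arithmetic if and only if both of the following hold:

* The traces of $\Delta^{(2)}$ are algebraic integers, and every embedding $K\to\mathbb C$ other than the inclusion and its conjugate sends them into $[-2,2]$.
* Up to conjugacy, $\Delta^{(2)}$ is a lattice in $\mathrm{SL}_2(\mathbb R)$ if $K\subset\mathbb R$, and in $\mathrm{SL}_2(\mathbb C)$ otherwise.

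**(Q5) Strong approximation and expansion.** Suppose a finitely generated infinite subgroup of $\mathrm{GL}_d(\mathbb Z[1/q])$ has connected, simply connected, semisimple Zariski closure $\mathbf G$. After $q$ is replaced by a multiple, the subgroup is dense in $\prod_{p\nmid q}\mathbf G(\mathbb Z_p)$ [N, Theorem 5.4]. For each fixed $r$, its Cayley graphs modulo $m^r$, with $m$ square-free and prime to $q$, form a family of expanders [SG, Theorem 1]. The case $r=1$ is the Golsefidy–Varjú theorem used in [Sa].

**The upper bounds in Theorem 1.** Every closed geodesic meets a fixed compact set. So a loxodromic element of length at most $X$ has a conjugate that moves $o$ by at most $X+O(1)$. There are only finitely many non-loxodromic traces. This gives the upper bound in (c).

For (a), use (Q4) with $\Delta=\tilde\Gamma$. In each coset of $\Delta^{(2)}$ containing a nonzero trace, choose $g$ with $\operatorname{tr}g\ne0$. For $\gamma\in\Delta^{(2)}$,
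$$\operatorname{tr}(g)\operatorname{tr}(g\gamma)=\operatorname{tr}(g^2\gamma)+\operatorname{tr}\gamma .$$
The right side is an integer of $K$ whose remaining conjugates are bounded by $4$. Taking norms of differences shows that such integers form a uniformly discrete subset of $\mathbb R$ if $\delta=1$, and of $\mathbb C$ if $\delta=2$. Hence $\mathcal T(Y)\ll Y^\delta$.

## 3. Random walks adapted to the hyperbolic metric

Realizing Patterson–Sullivan measures as stationary measures is an idea of Connell and Muchnik [CM]. We need a finitely supported approximation in which the weight on $\Omega$ does not degenerate.

**Proposition 3.** *There is $\epsilon_0\in(0,1/\#\Omega)$ such that, for every $\theta>0$, some finitely supported probability measure $\mu$ on $\Lambda$ satisfies*
$$\mu(s)\ge\epsilon_0\quad(s\in\Omega),\qquad \mu^{*N}(\gamma)\ll e^{\theta N}\|\gamma\|^{-2\delta}\quad(\gamma\in\Lambda,\ N\ge1).$$

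*Proof.* **Step 1.** We show that a finite positive measure $\omega$ on $\partial\Lambda$ with $\int f_\gamma\,d\omega\ge1$ for all $\gamma$ satisfies $\omega\ge\nu$.

Let $w$ be the density of the absolutely continuous part of $\omega$ with respect to $\nu$. By (Q1) and the Besicovitch differentiation theorem, $\nu$-almost every $\xi$ is conical and the measure $\omega_\xi=|\omega-w(\xi)\nu|$ satisfies
$$\omega_\xi(B(\xi,r))=o(\nu(B(\xi,r)))\qquad(r\to0).$$
Fix such a $\xi$. Choose $\gamma_jo\to\xi$ with $|\gamma_jo-\xi|\ll r_j:=1-|\gamma_jo|$. Then, uniformly in $j$ and $\xi'$,
$$f_{\gamma_j}(\xi')\asymp k_j(\xi'):=r_j^\delta\,(r_j+|\xi-\xi'|)^{-2\delta}.$$

Given $\epsilon>0$, choose $r_*$ such that $\omega_\xi(B(\xi,r))\le\epsilon\nu(B(\xi,r))$ for $r\le r_*$. The superlevel sets of $k_j$ are balls about $\xi$, so
$$\int_{B(\xi,r_*)}k_j\,d\omega_\xi\le\epsilon\int k_j\,d\nu\ll\epsilon .$$
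Outside this ball $k_j\to0$ uniformly. Hence $\int f_{\gamma_j}\,d\omega\to w(\xi)$. So $w\ge1$ almost everywhere, as required.

**Step 2.** Choose $\epsilon_0$ so that $F=1-\epsilon_0\sum_{s\in\Omega}f_s$ is positive on $\partial\Lambda$. Let $0<m<\int F\,d\nu=1-\epsilon_0\#\Omega$. We claim that some finite convex combination of the functions $mf_\gamma$ is everywhere less than $F$.

Otherwise, the Hahn–Banach theorem separates these combinations from the open convex set $\{F'\in C(\partial\Lambda):F'<F\}$. We obtain a nonzero signed measure $\omega$ with $\int F'\,d\omega\le m\int f_\gamma\,d\omega$ for all $F'<F$ and all $\gamma$. Since $F'$ can be decreased arbitrarily, $\omega$ is positive. Normalize it so that $\int F\,d\omega=m$. Then $\int f_\gamma\,d\omega\ge1$ for all $\gamma$. Step 1 gives $m\ge\int F\,d\nu$, a contradiction.

**Step 3.** Taking $m$ close to $\int F\,d\nu$, we obtain a finitely supported $a:\Lambda\to[0,\infty)$ with
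$$a\ge\epsilon_0\text{ on }\Omega,\qquad\sum_\gamma a(\gamma)f_\gamma\le1,\qquad e^{-\theta}\le\sum_\gamma a(\gamma)\le1 .$$
The cocycle identity gives $\sum_\gamma a^{*N}(\gamma)f_\gamma\le1$ for all $N$.

Given $\gamma$, choose $\xi\in\partial\Lambda$ at distance at least $\frac12\operatorname{diam}\partial\Lambda$ from $\gamma^{-1}o$. Then $f_\gamma(\gamma\xi)=1/f_{\gamma^{-1}}(\xi)\gg\|\gamma\|^{2\delta}$. Hence $a^{*N}(\gamma)\ll\|\gamma\|^{-2\delta}$. Let $\mu$ be the normalization of $a$. ∎

The uniform weight on $\Omega$ is used as in [Sa, §3.4]. Suppose a unitary representation $\pi$ satisfies $\max_{s\in\Omega}\|\pi(s)v-v\|\ge\kappa\|v\|$ for all $v$. For a unit vector $v$ and a maximizing $s$, the parallelogram law gives $\|v+\pi(s)v\|\le2-\kappa^2/4$. So every probability measure $\mu$ with $\mu\ge\epsilon_0$ on $\Omega$ satisfies
$$\|\pi(\mu)\|\le1-\epsilon_0\kappa^2/4.\tag{1}$$

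For $\mu$ as in Proposition 3, let $W_N$ be a random element with law $\mu^{*N}$. Then $|W_N|=O(N)$. By Kingman's theorem, $N^{-1}\log\|W_N\|$ converges in $L^1$ to a constant $\chi\ge0$. Put $h=\lim H(W_N)/N$. We have
$$2\delta\chi\le h+\theta,\qquad h\ge h_0>0,\tag{2}$$
where $h_0$ is independent of $\theta$. The first inequality follows from the pointwise bound in Proposition 3. For the second, apply (1) to the regular representation of the non-amenable group $\Lambda$, which gives $\mu^{*N}(\gamma)\le e^{-h_0N}$.

## 4. Three counting lemmas

Fix an integer $q\ge1$. For a number field $E$, let $\Sigma(E)$ be the set of embeddings $\sigma:E\to\overline{\mathbb Q}_p$ with $p\mid q$ or $p=\infty$. Here $\overline{\mathbb Q}_\infty=\mathbb C$, and each target has its standard absolute value. For nonzero $x\in\mathcal O_E[1/q]$, the product formula reads
$$\prod_{\sigma\in\Sigma(E)}|\sigma x|=\#\big(\mathcal O_E[1/q]/(x)\big).\tag{3}$$
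Given a constant $C$, call $x$ *$N$-bounded* if $|\sigma x|\le e^{CN}$ for all $\sigma\in\Sigma(E)$.

**Lemma 4.** *Fix $q$, $C$ and $d$. The following hold as $N\to\infty$, uniformly over fields $E$ of degree at most $d$.*

*(i) A nonzero ideal of $\mathcal O_E[1/q]$ has at most $N^{O(1)}$ $N$-bounded generators.*

*(ii) A nonzero $N$-bounded element has at most $e^{o(N)}$ $N$-bounded divisors.*

*Proof.* (i) By (3), a nonzero $N$-bounded $x$ has $\log|\sigma x|=O(N)$ for all $\sigma$. So the vectors $(\log|\sigma x|)_\sigma$ lie in $N^{O(1)}$ unit cubes. The ratio $y$ of two generators in the same cube lies in $\mathcal O_E[1/q]$ and has all $|\sigma y|\le e$. The coefficients of its characteristic polynomial over $\mathbb Q$ have bounded size and bounded denominator. So there are $O(1)$ possible ratios.

(ii) An ideal of norm $M$ has at most $\tau(M)^d$ ideal divisors, where $\tau(M)=M^{o(1)}$ is the usual divisor function. Here $M\le e^{O(N)}$. Apply (i) to each ideal divisor. ∎

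**Lemma 5.** *Fix an algebraic specialization $\rho$ and $C>0$. Suppose $|P|\le CN$ and $\operatorname{tr}\rho(P)\ne\pm2$. For any $u,v$, at most $e^{o(N)}$ matrices $Z=\rho(A)$ with $|A|\le CN$ satisfy*
$$\operatorname{tr}Z=u,\qquad\operatorname{tr}(Z\rho(P))=v$$
*and share no eigenvector with $\rho(P)$. The bound is uniform in $P,u,v$.*

*Proof.* Choose a number field $L$ and $q$ with $\rho(\Lambda)\subset\mathrm{SL}_2(\mathcal O_L[1/q])$. Let $\lambda^{\pm1}$ be the eigenvalues of $\rho(P)$, and put $E=L(\lambda)$.

In an eigenbasis of $\rho(P)$, write $Z=\begin{pmatrix}a&b\\c&d\end{pmatrix}$. The equations $a+d=u$ and $\lambda a+\lambda^{-1}d=v$ determine $a$, $d$ and $bc=ad-1$. By hypothesis $bc\ne0$.

For two solutions $Z,Z'$ put
$$z(Z,Z')=\operatorname{tr}\big((\rho(P)-\lambda^{-1})Z(\rho(P)-\lambda)Z'\big)=-(\lambda-\lambda^{-1})^2\,bc'.$$
Fix one solution $Z_0$. Then $z(Z,Z_0)$ determines $Z$, and
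$$z(Z,Z_0)\,z(Z_0,Z)=z(Z_0,Z_0)^2\ne0 .$$
The trace expression shows that these numbers lie in $\mathcal O_E[1/q]$ and are $N$-bounded for a fixed larger constant. Apply Lemma 4(ii). ∎

**Lemma 6.** *Fix an algebraic specialization $\rho$ and $C>0$. Uniformly in $l\ge0$,*
$$\#\{\operatorname{tr}\rho(\gamma):|\gamma|\le CN,\ l(\gamma)=l\}\le N^{O(1)}.$$

*Proof.* We may assume $l>0$. Let $F$ be the fraction field of $R$. Let $\gamma$ have trace $t$ and eigenvalue $\lambda$, with $\lambda\bar\lambda=e^l$.

The extension $F(\lambda,\bar\lambda)/F$ is Galois of degree at most $4$. Its automorphisms send $\lambda\mapsto\lambda^{\pm1}$ and $\bar\lambda\mapsto\bar\lambda^{\pm1}$. Comparing absolute values shows that an automorphism fixing $e^l$ also fixes $\lambda$. So $\lambda\in F(e^l)$. Thus $t^2-4$ lies in one of at most four square classes of $F$, and these classes depend only on $l$.

If $t^2-4$ and $t'^2-4$ lie in the same class, their product is a square in $F$. It is then a square in the integrally closed ring $R$. Apply the homomorphism $\varphi:R\to\mathcal O_L[1/q]$ that defines $\rho$. It follows that the eigenvalues of all the matrices $\rho(\gamma)$ in question lie in at most four extensions $E/L$ of degree at most $2$. They are $N$-bounded units of $\mathcal O_E[1/q]$, so Lemma 4(i) applies. ∎

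## 5. Proof of Theorem 1(a) and (c)

Fix $\theta>0$ and take $\mu$ from Proposition 3. For a specialization $\rho$, put $h(\rho)=\lim H(\rho(W_N))/N$.

**Proposition 7.** *Let $\rho_1,\dots,\rho_J$ be algebraic specializations with no finite orbit on $\mathbb P^1(\mathbb C)$. Suppose $P_1,\dots,P_J\in\Lambda$ satisfy*
$$\operatorname{tr}\rho_j(P_j)\ne\pm2,\qquad\rho_i(P_j)=I\quad(i<j).$$
*Put $h_*=\min_jh(\rho_j)$. Then*
$$\liminf_{X\to\infty}\frac{\log\mathcal L(X)}X\ge\delta\,(1-2^{-J})\,\frac{h_*}{h+2\theta}.$$

*Proof.* Let $T_j(\gamma)=(\operatorname{tr}\rho_i(\gamma))_{i\le j}$. Define finite sets $F_0=\{1\}$ and $F_j=F_{j-1}\cup F_{j-1}P_j$. Put
$$a_j=\max_{g\in F_j}H(T_j(W_Ng)),\qquad a_0=0 .$$

Let $g\in F_{j-1}$ attain $a_{j-1}$, and put $A=W_Ng$. The variable $T_{j-1}(A)=T_{j-1}(AP_j)$ is a function of $T_j(A)$, and also a function of $T_j(AP_j)$. Submodularity of entropy gives
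$$2a_j\ge H(T_j(A))+H(T_j(AP_j))\ge a_{j-1}+H\big(\operatorname{tr}\rho_j(A),\operatorname{tr}\rho_j(AP_j)\big).\tag{4}$$

On each orbit of $\rho_j(\Lambda)$ in $\mathbb P^1(\mathbb C)$, the walk induces an irreducible Markov chain that preserves the infinite counting measure. Such a chain is not positive recurrent, so its $N$-step transition probabilities tend to $0$. Hence $\rho_j(A)$ shares an eigenvector with $\rho_j(P_j)$ with probability $o(1)$.

Off this event, Lemma 5 leaves $e^{o(N)}$ possibilities for $\rho_j(A)$ once the two traces are known. On the event there are at most $e^{O(N)}$ possibilities. So the last entropy in (4) is at least $H(\rho_j(A))-o(N)\ge h_*N-o(N)$. By induction,
$$a_J\ge(1-2^{-J})h_*N-o(N).$$

Now let $A=W_Ng$ attain $a_J$. Lemma 6 gives $a_J\le H(l(A))+O(\log N)$. By (2), with probability $1-o(1)$ we have $l(A)\le X_N:=(h+2\theta)N/\delta$. Therefore $H(l(A))\le\log\mathcal L(X_N)+o(N)$. Since $\mathcal L$ is nondecreasing, the result follows. ∎

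**Proof of (a).** By (Q4), we may assume that $R$ lies in a number field. Apply Proposition 7 with $J=1$, with $\rho_1$ the identity, and with $P_1$ loxodromic. Then $h_*=h\ge h_0$. Letting $\theta\to0$ gives the lower bound $\delta/2$. ∎

For the rest of this section, suppose some trace of $\Gamma$ is transcendental. Taking a power, we find $B\in\Lambda$ with transcendental trace.

Let $V$ be the connected component of $\operatorname{Hom}(R,\mathbb C)$ containing the inclusion. It is a smooth irreducible affine variety defined over $\overline{\mathbb Q}$, and we give it the classical topology. Each $x\in V$ gives a specialization $\rho_x$. Put $t_\gamma(x)=\operatorname{tr}\rho_x(\gamma)$. The next lemma is a variant of Sullivan's stability argument [Su2].

**Lemma 8.** *There is $y\in V$ such that $\rho_y$ is discrete and faithful, and every neighbourhood of $y$ contains a point $x$ with $\rho_x$ algebraic and not faithful.*

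*Proof.* Let $\mathcal D\subset V$ be the discrete faithful locus. It is nonempty, and it is closed by (Q2).

The function $t_B$ takes both algebraic and transcendental values on $V$. It is therefore nonconstant, and so omits only finitely many complex values. In particular it takes a value $2\cos(\pi/n)$ with $n\ge2$. At such a point $\rho_x(B)$ has finite order. So $\mathcal D\ne V$, and $\mathcal D$ has a boundary point $y\in\mathcal D$.

Suppose that $\rho_x$ is faithful for all $x$ in a connected open neighbourhood $U$ of $y$. A nonconstant $t_\gamma$ is an open map on $U$ and omits the values $2\cos\pi r$ with $r\in\mathbb Q\cap(0,1)$. It therefore omits $[-2,2]$. By the theorems of Montel and Hurwitz, a sequence of trace functions that tends to $2$ at one point of $U$ tends to $2$ throughout $U$.

Since $y$ is a boundary point, $\rho_x$ is not discrete for some $x\in U$. Choose $\gamma_n\ne1$ with $\rho_x(\gamma_n)\to I$. Choose $s_1,s_2\in\Lambda$ whose images under $\rho_y$ are loxodromic with no common fixed point. The functions $t_{\gamma_n}$ and $t_{[\gamma_n,s_i]}$ tend to $2$ at $x$, hence at $y$.

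By (Q2), the groups $\rho_y\langle\gamma_n,s_i\rangle$ are elementary for large $n$. They are discrete and torsion-free, so $\rho_y(\gamma_n)$ fixes both fixed points of each $\rho_y(s_i)$. This forces $\gamma_n=1$, a contradiction.

So every neighbourhood of $y$ meets a set $\{x:\rho_x(\gamma)=I\}$ with $\gamma\ne1$. Such a set is a variety over $\overline{\mathbb Q}$, so its algebraic points are dense in it. ∎

**Lemma 9.** *We have $\liminf_{x\to y}h(\rho_x)\ge h$.*

*Proof.* Let $x_n\to y$, and let $\omega_n$ be a stationary measure on $\mathbb P^1(\mathbb C)$ for the image of $\mu$ under $\rho_{x_n}$. Any weak limit is stationary for $\rho_y$. So $\omega_n$ converges to the unique stationary measure $\omega$ for $\rho_y$. Relative entropy is jointly lower semicontinuous under weak convergence. Hence (Q3) gives
$$\liminf_n h(\rho_{x_n})\ge\sum_\gamma\mu(\gamma)\,D(\rho_y(\gamma)\omega\,\|\,\omega)=h(\rho_y)=h.\qquad∎$$

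**Proof of (c).** Every nontrivial normal subgroup of the discrete torsion-free group $\rho_y(\Lambda)$ is non-elementary. Two such subgroups intersect nontrivially, since otherwise they would commute.

Choose a neighbourhood $U$ of $y$ on which $h(\rho_x)\ge h-\theta$, and on which $\rho_x(s_1),\rho_x(s_2)$ remain loxodromic with no common fixed point. For $x\in U$, the representation $\rho_x$ has no finite orbit.

We construct non-faithful algebraic specializations $\rho_1,\rho_2,\dots$ in $U$ inductively. Given $\rho_1,\dots,\rho_{j-1}$, the intersection of their kernels is nontrivial. Choose $P_j$ in it with $\rho_y(P_j)$ loxodromic. By Lemma 8, choose $\rho_j$ so close to $\rho_y$ that $\operatorname{tr}\rho_j(P_j)\ne\pm2$.

Proposition 7 now applies for every $J$, and gives
$$\liminf_{X\to\infty}\frac{\log\mathcal L(X)}X\ge\delta\,\frac{h-\theta}{h+2\theta}.$$
Let $\theta\to0$, using $h\ge h_0$. ∎

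## 6. Proof of Theorem 1(b)

By (c), we may assume that all traces are algebraic. Conjugate so that $R$ lies in a number field $L$. Replace $\Lambda$ by $\Lambda^{(2)}$, and choose $\Omega$ and $\epsilon_0$ for this group. By (Q4), every finite-index subgroup of $\Lambda$ has trace field $K\subset L$.

### 6.1. An element of excess height

Let $\varrho(t)\ge1$ be the larger absolute value of the roots of $z^2-tz+1$. For $t\in K$ put
$$m(t)=\sum_{p\le\infty}\ \sum_{\tau:K\to\overline{\mathbb Q}_p}\log\varrho(\tau t).$$

**Lemma 10.** *If $\Gamma$ is not arithmetic, some loxodromic $B_0\in\Lambda$ has $m(\operatorname{tr}B_0)>\delta\,l(B_0)/2$.*

*Proof.* Put $e_K=1$ if $K\subset\mathbb R$, and $e_K=2$ otherwise. By (Q1) and (Q4), $\delta\le e_K$. The inclusion of $K$ and its conjugate contribute $e_K\,l(\gamma)/2$ to $m(\operatorname{tr}\gamma)$. All other terms are nonnegative.

If the lemma fails, then $\delta=e_K$ and all the other terms vanish for every loxodromic $\gamma$. They also vanish for the traces $\pm2$. This is the first condition for arithmeticity in (Q4). The second follows from $\delta=e_K$ and (Q1). ∎

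Put $m_0=m(\operatorname{tr}B_0)$ and $l_0=l(B_0)/2$. Fix $n$ with
$$(2n-1)m_0>2n\delta l_0.\tag{5}$$
Define polynomials by $U_0=0$, $U_1=1$ and $U_{j+1}(t)=tU_j(t)-U_{j-1}(t)$. Then $U:=U_{2n}$ is monic of degree $2n-1$ and has simple roots. For $B\in\mathrm{SL}_2$ with trace $t$, the Cayley–Hamilton theorem gives
$$B^{2n}=U(t)B-U_{2n-1}(t)I.\tag{6}$$
Taking determinants shows that $U_{2n-1}^2\equiv1\pmod U$ in $\mathbb Z[t]$.

### 6.2. Traces in residue classes

Choose $q$ divisible by the discriminant of $U$ and such that $\Lambda\subset\mathrm{SL}_2(\mathcal O_L[1/q])$. Put $\mathcal O=\mathcal O_K[1/q]$. For a nonzero ideal $\mathfrak q\subset\mathcal O$, let $\operatorname{Nm}\mathfrak q$ be its norm and $d(\mathfrak q)$ its number of divisors.

**Lemma 11.** *After replacing $q$ by a multiple, for each $r$ there is $\alpha_r>0$ with the following property. Let $W_N$ have law $\mu^{*N}$, where $\mu$ is any probability measure with $\mu\ge\epsilon_0$ on $\Omega$. Suppose every prime divides $\mathfrak q$ to order at most $r$, and $\operatorname{Nm}\mathfrak q\le e^{\alpha_rN}$. Then, for all $g,g'\in\Lambda$ and $x\in\mathcal O/\mathfrak q$,*
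$$\mathbb P\big(\operatorname{tr}(gW_Ng')\equiv x\big)\le2\zeta_K(2)\,\frac{d(\mathfrak q)}{\operatorname{Nm}\mathfrak q}.$$

*Proof.* Let $\mathbf G$ be the restriction of scalars to $\mathbb Q$ of the norm-one group of the quaternion algebra spanned by $\Lambda$ over $K$. Then $\mathbf G(\mathbb C)=\prod_{\tau:K\to\mathbb C}\mathrm{SL}_2(\mathbb C)$.

We first check that $\Lambda$ is Zariski dense in $\mathbf G$. It embeds in each factor and is not virtually solvable, so its closure projects onto each factor. Suppose the closure is proper. By Goursat's lemma, its Lie algebra projects, in some pair of factors $\tau\ne\tau'$, to the graph of an automorphism of $\mathfrak{sl}_2$. This automorphism is inner, and $\Lambda$ normalizes the graph. So the two representations of $\Lambda$ are conjugate up to a sign character. Then $\tau$ and $\tau'$ agree on the traces of a subgroup of index at most $2$. Those traces generate $K$, a contradiction.

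The $\mathcal O$-span of $\Lambda$ is an order in the quaternion algebra. After enlarging $q$, its completion at every prime of $\mathcal O$ is a full matrix ring. Apply (Q5) to the action of $\Lambda$ on this order, viewed as a free $\mathbb Z[1/q]$-module. Enlarging $q$ once more, we obtain surjections
$$\Lambda\to G_{\mathfrak q}:=\mathrm{SL}_2(\mathcal O/\mathfrak q)$$
compatible with traces.

For $\mathfrak q$ with exponents at most $r$, expansion gives the hypothesis of (1) on the mean-zero functions on $G_{\mathfrak q}$, with a constant $\kappa_r>0$ independent of $\mathfrak q$. Put $\alpha_r=\epsilon_0\kappa_r^2/12$. Since $\#G_{\mathfrak q}\le(\operatorname{Nm}\mathfrak q)^3$, each element of $G_{\mathfrak q}$ has probability at most
$$1/\#G_{\mathfrak q}+e^{-3\alpha_rN}\le2/\#G_{\mathfrak q}.$$

It remains to count matrices of a given trace. Work modulo $\mathfrak p^j$, and put $Q=\operatorname{Nm}\mathfrak p$. There are $Q^j$ choices of diagonal entries, and each fixes the product $bc$ of the other two entries. Sorting by the valuation of $b$ gives at most $(j+1)Q^j$ pairs $(b,c)$. Also $\#G_{\mathfrak p^j}=Q^{3j}(1-Q^{-2})$. Multiplying over the primes dividing $\mathfrak q$ proves the lemma. ∎

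From now on $q$ is fixed, and $\Sigma=\Sigma(L)$. At finite places, $\|\sigma g\|$ denotes the largest absolute value of an entry of $\sigma g$.

### 6.3. An element whose square is scalar modulo a large ideal

The following lemma is in the spirit of Abels–Margulis–Soifer [AMS].

**Lemma 12.** *There are a finite set $\Psi\subset\Lambda$ and $c_0>0$ such that, for every $g\in\Lambda$, some $\psi\in\Psi$ satisfies*
$$|\sigma U(\operatorname{tr}g\psi)|\ge c_0\|\sigma g\|^{2n-1}\qquad\text{for all }\sigma\in\Sigma.$$

*Proof.* The group $\Lambda$ is Zariski dense in $\mathrm{SL}_2$, which is irreducible and lies in no affine hyperplane of $M_2$. So we can choose inductively a set $\Psi$ of more than $4(2n-1)\#\Sigma$ elements, any five of which are affinely independent.

For any five of them and any $\sigma$, the linear map $(Z,z)\mapsto(\operatorname{tr}(Z\,\sigma\psi_i)-z)_{i\le5}$ is invertible. Hence $\max_i|\operatorname{tr}(Z\,\sigma\psi_i)-z|\ge c_1\|Z\|$ for a fixed $c_1>0$.

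Thus, for each $\sigma$ and each root $z$ of $U$, at most four $\psi\in\Psi$ have $|\sigma\operatorname{tr}(g\psi)-z|<c_1\|\sigma g\|$. Some $\psi$ avoids all these exceptions. Multiply over the roots of $U$. ∎

**Proposition 13.** *There are positive constants $r,a,b,C$, with $b>2\delta a$, such that for every large integer $k$ there are a loxodromic $P\in\Lambda$, an ideal $\mathfrak q\subset\mathcal O$ and a unit $\varepsilon$ of $\mathcal O/\mathfrak q$ satisfying:*

1. *$|P|\le Ck$ and $\|P\|\le e^{ak}$;*
2. *$e^{bk}\le\operatorname{Nm}\mathfrak q\le e^{Ck}$, and every prime divides $\mathfrak q$ to order at most $r$;*
3. *$\operatorname{tr}(AP)\equiv\varepsilon\operatorname{tr}(AP^{-1})\pmod{\mathfrak q}$ for all $A\in\Lambda$.*

*Proof.* Put $\operatorname{Ht}(g)=\prod_{\sigma\in\Sigma}\|\sigma g\|^{1/[L:K]}$. This function is submultiplicative. Since norms dominate spectral radii, $\operatorname{Ht}(B_0^k)\ge e^{m_0k}$. Also $\|B_0^k\|\ll e^{l_0k}$.

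Choose $C_1>0$ with $\operatorname{Ht}(s),\|s\|\le e^{C_1}$ for all $s\in\Omega$. By (5), we can fix $\eta>0$ so small that
$$a=n(l_0+2C_1\eta),\qquad b=(2n-1)(m_0-2C_1\eta)$$
satisfy $b>2\delta a$. Next fix $r_0$ so large that
$$\#\Psi\cdot(2n-1)\cdot2\zeta_K(2)\,(r_0+1)\sum_{\mathfrak p}(\operatorname{Nm}\mathfrak p)^{-r_0}<1 .$$

Let $j=\lceil\eta k\rceil$. Call a prime $\mathfrak p$ of $\mathcal O$ *small* if $(\operatorname{Nm}\mathfrak p)^{r_0}\le e^{\alpha_{r_0}j}$. By Hensel's lemma, $U$ has at most $2n-1$ roots modulo $\mathfrak p^{r_0}$. Apply Lemma 11 to $j$ steps of the uniform walk on $\Omega$, and take a union bound. We obtain $W\in\Lambda$ with $|W|\le j$ such that
$$U(\operatorname{tr}B_0^kW\psi)\notin\mathfrak p^{r_0}\qquad\text{for all small }\mathfrak p\text{ and all }\psi\in\Psi .$$

Choose $\psi$ by Lemma 12 for $g=B_0^kW$, and put
$$B=B_0^kW\psi,\qquad t=\operatorname{tr}B,\qquad P=B^n,\qquad\mathfrak q=U(t)\mathcal O .$$
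For large $k$ and a suitable $C$, item 1 and the bound $\operatorname{Nm}\mathfrak q\le e^{Ck}$ follow from submultiplicativity. By (3) and Lemma 12,
$$\operatorname{Nm}\mathfrak q\gg\operatorname{Ht}(B_0^kW)^{2n-1}\ge e^{(2n-1)(m_0k-C_1j)}.$$
So $\operatorname{Nm}\mathfrak q\ge e^{bk}$ for large $k$. In particular $t\ne\pm2$, and $P$ is loxodromic.

Small primes divide $\mathfrak q$ to order less than $r_0$. Every other prime has $\log\operatorname{Nm}\mathfrak p>\alpha_{r_0}\eta k/r_0$, so it divides $\mathfrak q$ to order at most $Cr_0/(\alpha_{r_0}\eta)$. This proves item 2.

Finally, multiply (6) on the left by $AP^{-1}$ and take traces. This gives item 3 with $\varepsilon=-U_{2n-1}(t)$. ∎

### 6.4. The count

With the constants of Proposition 13, put
$$\beta=\alpha_r/C,\qquad\theta=\tfrac15\,(b/2-\delta a)\,\beta>0 .$$
Only now choose $\mu$ from Proposition 3, for this $\theta$. This order is legitimate because $\alpha_r$ depends on $\epsilon_0$ but not on $\mu$.

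For large $N$, take $P,\mathfrak q,\varepsilon$ from Proposition 13 with $k=\lfloor\beta N\rfloor$. Then $\operatorname{Nm}\mathfrak q\le e^{\alpha_rN}$. Define
$$\mathcal A=\{A\in\operatorname{supp}\mu^{*N}:e^{(\chi-\theta)N}\le\|A\|\le e^{(\chi+\theta)N}\},\qquad T=\operatorname{tr}(\mathcal AP\cup\mathcal AP^{-1}).$$
For large $N$ we have $\mu^{*N}(\mathcal A)\ge\frac12$.

For $x\in\mathcal O/\mathfrak q$, let $T_x$ be the set of elements of $T$ congruent to $x$, and put
$$p_x=\mu^{*N}\{A\in\mathcal A:\operatorname{tr}(AP^{-1})\equiv x\}.$$
We bound $p_x$ in two ways. First, Lemma 11 and the bound $d(\mathfrak q)\le e^{o(N)}$ give
$$p_x\le e^{(-b\beta+o(1))N}.\tag{7}$$

Second, if $A$ contributes to $p_x$, then the pair $(\operatorname{tr}AP^{-1},\operatorname{tr}AP)$ lies in $T_x\times T_{\varepsilon x}$. Each pair arises from at most $e^{o(N)}$ elements $A$. To see this, apply Lemma 5 with the identity specialization, with $Z=AP^{-1}$, and with $P^2$ in place of $P$. That lemma omits the matrices $Z$ sharing an eigenvector with $P$. By discreteness, such a $Z$ shares both eigenlines of $P$, so the two traces determine it.

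By Proposition 3 and $\delta\le2$, each $A\in\mathcal A$ has mass $\ll e^{(-2\delta\chi+5\theta)N}$. Therefore
$$p_x\le e^{(-2\delta\chi+5\theta+o(1))N}\,\#T_x\,\#T_{\varepsilon x}.\tag{8}$$

Take the geometric mean of (7) and (8), and sum over $x$. Since $\varepsilon$ is a unit, the Cauchy–Schwarz inequality gives $\sum_x(\#T_x\,\#T_{\varepsilon x})^{1/2}\le\#T$. As $\sum_xp_x\ge\frac12$, we obtain
$$\log\#T\ge\big(\delta\chi+\tfrac12b\beta-\tfrac52\theta-o(1)\big)N .$$

Put $\chi'=\chi+\theta+a\beta$. By the choice of $\theta$ and $\delta\le2$,
$$\delta\chi+\tfrac12b\beta-\tfrac52\theta=\delta\chi'+5\theta-\delta\theta-\tfrac52\theta\ge\delta\chi'+\tfrac12\theta .$$

Every element of $\mathcal AP^{\pm1}$ has translation length at most $2\chi'N$ and word length $O(N)$. By Lemma 6, each length accounts for at most $N^{O(1)}$ elements of $T$. Hence
$$\log\mathcal L(2\chi'N)\ge\big(\delta\chi'+\tfrac12\theta-o(1)\big)N .$$
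Since $\mathcal L$ is nondecreasing,
$$\liminf_{X\to\infty}\frac{\log\mathcal L(X)}X\ge\frac\delta2+\frac{\theta}{4\chi'}>\frac\delta2 .$$

This proves (b). The statements for $\mathcal T$ follow from $\mathcal L(X)\le\mathcal T(2\cosh(X/2))$ and the upper bounds in Section 2. ∎
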